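\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[Collisions of porous medium fronts]{Optimal regularity for the porous medium equation at collisions of fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal spatial regularity of the pressure in the porous medium equation near a point where two fronts collide, for every $m>1$ and in every dimension $N\ge2$. Unless the fronts meet at the same instant along a whole piece of hypersurface, the pressure is not Lipschitz continuous. Its modulus of continuity is asymptotic to $\frac{(m-1)a}{\pi}\,r\log\log\frac1r$, where $a$ is the speed of the faster front. The proof combines barriers for the degenerate equation satisfied by quotients of solutions of a linearized problem with compactness and rigidity arguments. As a consequence, the pressure gradient blows up when any two initially distant droplets merge.
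\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the regularity of nonnegative solutions to the porous medium equation
\begin{equation}\label{pme}
\begin{cases}
\partial_tu=\Delta u^m&\text{in }\R^N\times(0,\infty),\\
u(\cdot,0)=u_0&\text{in }\R^N,
\end{cases}
\end{equation}
when two portions of the support run into each other. Here $N\ge2$, $m>1$, and $u_0\ge0$ is bounded with compact support. The natural variable is the \emph{pressure} $v=\frac m{m-1}u^{m-1}$, which satisfies
\[
v_t=(m-1)v\Delta v+|\nabla v|^2\quad\text{in }\{u>0\}.
\]
The symbols $\nabla$ and $\Delta$ refer to the space variables. The velocity of the flow is $-\nabla v$, so Lipschitz continuity of $v$ in space means that the velocity is bounded.

In one dimension the pressure is Lipschitz continuous for positive times, by a theorem of Aronson \cite{Ar}. In higher dimensions it is H\"older continuous \cite{CF}. It becomes Lipschitz once the support has covered a ball containing the initial support \cite{CVW}, and for large times it is smooth up to the free boundary \cite{CW,Ko,KKV}. There are also local criteria. Kienzler, Koch and V\'azquez \cite{KKV} proved smoothness near flat fronts, and Liu, Wang and Zhou \cite{LWZ} recently proved it, outside the initial support, wherever $v$ is monotone in a cone of directions. None of these Lipschitz or smoothness results applies at a point where the support changes topology.

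One such change, the focusing of a hole, has been studied in depth. The radial self-similar solutions of Aronson and Graveleau \cite{AG} have a pressure which is only H\"older continuous at the focusing time. They describe the general radial case \cite{AA1}, and nonradial self-similar solutions bifurcate from them \cite{AA2}. The numerical and formal analysis in \cite{AABL} indicates that elongated holes close differently, as a thin gap between two nearly parallel fronts.

We consider the \emph{collision} of two fronts, of which the simplest example is the merging of two Barenblatt solutions. To first order a collision is one-dimensional, so one might expect Aronson's Lipschitz bound to survive. To our knowledge this question was open even for two Barenblatt solutions. We show that the bound fails, and we find what replaces it.

\subsection*{Main results}
We write $x=(z,y)\in\R^{N-1}\times\R$. Balls are closed, and for $P=(x,t)$ we set $Q_r(P)=B_r(x)\times[t-r,t+r]$ and $Q_r^-(P)=B_r(x)\times[t-r,t]$. The center is omitted when it is the origin.

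\begin{definition}\label{def}
A point $P_0=(x_0,t_0)$ with $t_0>0$ and $x_0\notin\operatorname{supp}u_0$ is a \emph{collision point} with speeds $a\ge b>0$ if, after a rotation,
\[
\frac{v(x_0+rx,t_0+rt)}r\longrightarrow V(x,t):=a(at+y)_++b(bt-y)_+\quad\text{as }r\to0^+,
\]
locally uniformly in $\R^N\times(-\infty,0]$. Let $T(x)=\inf\{t:u(x,t)>0\}$ be the arrival time and, for a small fixed $y_0>0$, let
\[
F(z)=\max_{|y|\le y_0}T\big(x_0+(z,y)\big)
\]
be the time at which the gap above $z$ closes. The collision is \emph{simultaneous} if $F$ is constant near $z=0$.
\end{definition}

In a simultaneous collision the gap closes at one instant along a whole piece of hypersurface, as it does for a radially symmetric dry shell. We measure the regularity of $v$ near $P_0$ by
\[
\omega_\rho(r)=\sup\big\{|v(x,t)-v(x',t)|:\ (x,t),(x',t)\in Q_\rho(P_0),\ |x-x'|\le r\big\}.
\]

\begin{theorem}\label{main}
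Let $N\ge2$, $m>1$, and let $P_0$ be a collision point of a solution to \eqref{pme}, with speeds $a\ge b>0$.
\begin{enumerate}
\item[(i)] If the collision is simultaneous, then $\nabla v$ is bounded near $P_0$.
\item[(ii)] If it is not simultaneous, then
\begin{equation}\label{gradlaw}
\limsup_{P\to P_0,\ v(P)>0}\ \frac{|\nabla v(P)|}{\log\log(1/v(P))}=\frac{(m-1)a}\pi
\end{equation}
and
\begin{equation}\label{modlaw}
\lim_{\rho\to0}\liminf_{r\to0}\frac{\omega_\rho(r)}{r\log\log(1/r)}=\lim_{\rho\to0}\limsup_{r\to0}\frac{\omega_\rho(r)}{r\log\log(1/r)}=\frac{(m-1)a}\pi.
\end{equation}
\end{enumerate}
\end{theorem}

No symmetry, convexity or order of contact is assumed, and $F$ may have a minimum, a maximum or neither at $0$. The theorem does not address focusing points, where the pressure may be less regular. It shows that no hole is needed for the velocity to blow up, and that blow-up occurs for a large class of data.

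\begin{corollary}\label{cor}
Let $u_1,u_2\ge0$ be bounded, compactly supported and of positive mass, and let $u_0=u_1+u_2(\cdot-\xi)$. If $|\xi|$ is large enough, the solution to \eqref{pme} has a collision point which is not simultaneous. In particular \eqref{gradlaw} and \eqref{modlaw} hold there, and $\nabla v\notin L^\infty_{\rm loc}(\R^N\times(0,\infty))$.
\end{corollary}

For two Barenblatt solutions with initially disjoint supports the same conclusion holds at any distance, since their fronts are spheres which first touch at a single point.

Let us outline the argument. Near $P_0$ the two fronts enclose a thin dry wedge, whose edge moves with the large speed $1/\kappa$, where $\kappa\approx|\nabla F|$. The two sides of the wedge can influence each other only by going around this edge. We show that the influence is about $\exp(-\frac\pi{(m-1)a\kappa})$ per dyadic scale. The corner therefore persists down to the scale $r$ given by
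\[
\log\log\frac1r\approx\frac{\pi}{(m-1)a\kappa},
\]
and is rounded below it. On the rounded tip the pressure has slope about $1/\kappa$, which gives \eqref{modlaw}.

Several tools are adapted from earlier work. We use the Baiocchi transform $w=\int u^m\,dt$ and compare its derivatives by a barrier argument modelled on Caffarelli's for the Stefan problem \cite{Ca}; see \cite{CKM} for a recent version for Hele-Shaw flow. Our use of this barrier as a boundary Harnack principle is close to \cite{DS}. Quotients of solutions are treated as solutions of a degenerate equation, as in \cite{TTV}, and Lemma \ref{lyap} regularizes a degenerate weight, a device used for linear parabolic equations in \cite{AFV}. The number $\pi$ comes from the cycloidal metric of Daskalopoulos and Hamilton \cite{DH}.

\subsection*{Structure of the paper}
Section \ref{s2} introduces the Baiocchi transform and its basic estimates, and Section \ref{s3} contains three compactness lemmas. In Section \ref{s4} we prove that the corner persists, and in Section \ref{s5} we deduce the upper bound for the gradient. Section \ref{s6} gives a lower bound for supersolutions. We use it in Section \ref{s7} to show that the corner is eventually rounded, and then prove Theorem \ref{main} and Corollary \ref{cor}.

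\section{Setting and basic estimates}\label{s2}
We fix a solution and a collision point, and put
\[
\delta=m-1,\qquad k=\frac m{m-1},\qquad\mu=2m-1.
\]
Constants $C,c>0$ may depend on $N$, $m$, the solution and the point. Dependence on further parameters is indicated. We use the following standard facts, see \cite{AB,DF,Va}.
\begin{enumerate}
\item[(P1)] The comparison principle holds. Bounded local solutions satisfy H\"older estimates in smaller backward cylinders, depending only on their bound, and are smooth where positive. In particular, if $v\le M$ in $Q_1^-$ and $v(0,0)\ge1/M$, then $|\nabla v|+|D^2v|\le C_M$ in $Q^-_{1/C_M}$.
\item[(P2)] The Aronson--B\'enilan estimate $\Delta v\ge-C/t$ holds. Hence $v_t\ge|\nabla v|^2-Cv/t$ in $\{u>0\}$, and $t^Cv$ is nondecreasing in $t$.
\item[(P3)] A bounded solution which vanishes in a ball at some time vanishes in the concentric half ball for a short time afterwards. The support of a solution to \eqref{pme} is bounded on bounded time intervals.
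\end{enumerate}

\subsection{The Baiocchi transform}
By (P3) there are $\rho_*,t_*>0$, with $t_*<t_0$, such that $u(\cdot,t_*)=0$ in $B_{4\rho_*}(x_0)$. In $B_{4\rho_*}(x_0)\times[t_*,t_0+1]$ we set $w(x,t)=\int_{t_*}^tu^m(x,s)\,ds$. Then
\[
w_t=u^m,\qquad\Delta w=u,\qquad\{w>0\}=\{u>0\}=\{t>T(x)\}.
\]
In $\{u>0\}$ consider the operators
\[
L=\partial_t-\delta v\Delta,\qquad\LL=L-2m\nabla v\cdot\nabla .
\]
Differentiating $w_t=(\Delta w)^m$, we find that for every constant vector $\xi\in\R^{N+1}$ and every smooth $f$,
\begin{equation}\label{ids}
L\partial_\xi w=0,\qquad L\partial_{\xi\xi}w\ge0,\qquad Lw=-\delta u^m,\qquad L(w_tf)=w_t\LL f,\qquad\LL v=-\mu|\nabla v|^2.
\end{equation}
We call $h$ a \emph{supersolution} if $Lh\ge0$ in $\{u>0\}$ and $\liminf h\ge0$ at the free boundary. We call it a \emph{solution} if $h$ and $-h$ are both supersolutions. Inequalities involving such functions are understood in $\{u>0\}$. The weak maximum principle for $L$ holds in bounded open subsets of $\{u>0\}$, as it needs no lower bound on the diffusion coefficient.

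\begin{lemma}\label{barrier}
Given $\rho,M>0$ there is $\e_0>0$ with the following property. Suppose that $t_2-t_1\le M$, that $u(\cdot,t_1)=0$ in $B_\rho(\bar x)$, and that $w\le Mw_t$ in $B_\rho(\bar x)\times[t_1,t_2]$. If $h$ is a supersolution and $h\ge w_t-\e_0$ in this cylinder, then $h(\bar x,t_2)\ge0$.
\end{lemma}

\begin{proof}
Let $\varphi=c(1+t-t_1)|x-\bar x|^{2k}$. Since $(2k-2)m=2k$, we have $(\Delta\varphi)^m\le\varphi_t$ for $c=c(M)$ small. By Young's inequality,
\[
L(w-\varphi)=-\delta u^m-\varphi_t+mu^{m-1}\Delta\varphi\le(\Delta\varphi)^m-\varphi_t\le0.
\]
Thus $h-(w-\varphi)/M$ is a supersolution. It is nonnegative on the lateral boundary if $\e_0=c\rho^{2k}/M$, and hence everywhere. Evaluate it at $(\bar x,t_2)$.
\end{proof}

\begin{proposition}\label{basic}
There is $C_0\ge1$ such that, near $P_0$, the function $T$ is $C_0$-Lipschitz and
\begin{gather}
|\nabla w|\le C_0w_t,\qquad D^2_{x,t}w\ge-C_0w_tI\quad\text{in }\{u>0\},\label{semi}\\
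v(x,s)\le C_0v(x,t)\ \text{ for }s\le t,\qquad w\le C_0(t-T)_+w_t,\qquad v\ge(t-T)_+/C_0.\label{nondeg}
\end{gather}
\end{proposition}

\begin{proof}
The first two inequalities in \eqref{nondeg} follow from (P2), on the whole domain of $w$. By Schauder estimates, $w(\cdot,t)$ is bounded in $C^{2,\gamma}(B_{3\rho_*}(x_0))$ for some $\gamma>0$. As $w\ge0$, Taylor's formula gives $|\nabla w|\le Cw^{1/2}$ and $D^2w\ge-Cw^{\gamma/(2+\gamma)}I$ in $B_{2\rho_*}(x_0)$. For a unit vector $\xi=(e,s)\in\R^N\times\R$, (P2) yields
\[
\partial_{\xi\xi}w=\partial_{ee}w+2su\,\partial_ev+s^2uv_t\ge\partial_{ee}w-Cu\ge-Cw_t^{\gamma'}
\]
for some $\gamma'\in(0,1)$. Hence $C_0w_t\pm\partial_ew$ and $C_0w_t+\partial_{\xi\xi}w$ are supersolutions. Given $\e_0$, they exceed $w_t-\e_0$ if $C_0$ is large. Lemma \ref{barrier} with $t_1=t_*$ gives \eqref{semi}. In particular $w$ is nondecreasing in the directions $(e,C_0)$, $|e|\le1$, so $T$ is Lipschitz.

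It remains to bound $v$ from below. Let $w(\bar x,t)>0$ and maximize $w(\cdot,t)-c|x-\bar x|^{k+1}$ over $B_r(\bar x)$. At an interior maximum point, at distance $d$ from $\bar x$, we would have $0<u=\Delta w\le Ccd^{k-1}$ and
\[
(k+1)cd^k=|\nabla w|\le C_0u^m\le Cc^md^k,
\]
which is impossible for small $c$. So $w(\bar x,t+C_0r)\ge\max_{B_r(\bar x)}w(\cdot,t)\ge cr^{k+1}$. This gives $w\ge c(t-T)_+^{k+1}$, and then $w_t\ge c(t-T)_+^k$, as required.
\end{proof}

For small $\lambda>0$ define the smooth function $T_\lambda$ by $w(x,T_\lambda(x))=\lambda$. Then $T_\lambda\to T$ uniformly as $\lambda\to0$, and for unit vectors $e$,
\begin{equation}\label{level}
\nabla T_\lambda=-\frac{\nabla w}{w_t},\qquad\partial_{ee}T_\lambda=-\frac{\partial_{\xi\xi}w}{w_t}\le C,\quad\text{where }\xi=(e,\partial_eT_\lambda).
\end{equation}
In particular $T$ is semiconcave.

From now on we translate $P_0$ to the origin. For a point $X$ on the graph of $T$ and small $r$, the \emph{rescaling} at $X$ is
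\[
v^{X,r}=r^{-1}v(X+r\,\cdot),\qquad w^{X,r}=r^{-k-1}w(X+r\,\cdot).
\]
We only use $X$ and $r$ so close to $0$ that the rescaling satisfies Proposition \ref{basic} in $Q_{2R_0}$, where $R_0=4C_0$. The constant $C_0$ is unchanged. We usually drop the superscripts, and note that $T(0)=0$ for a rescaling. The following lemmas apply to all rescalings, with uniform constants.

\subsection{Linear estimates}
\begin{lemma}\label{carleson}
There is $\e_0>0$ such that, if $h$ is a supersolution and $h\ge w_t-\e_0r^k$ in $Q_r^-(P)$, then $h(P)\ge0$. Consequently, every solution $h$ satisfies
\[
|h(P)|\le Cr^{-k}w_t(P)\sup_{Q_r^-(P)}|h|.
\]
\end{lemma}

\begin{proof}
Scale to $r=1$ and write $P=(\bar x,\bar t)$. If $w_t(P)\ge\e_0$ there is nothing to prove. Otherwise $\bar t-T(\bar x)\le1/4$ by \eqref{nondeg}, provided $\e_0$ is small. Then $u(\cdot,\bar t-1/2)=0$ in $B_{1/(4C_0)}(\bar x)$, and Lemma \ref{barrier} applies. For the second claim use $w_t\pm\e_0r^kh/\sup|h|$.
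\end{proof}

\begin{lemma}\label{forward}
Suppose that $v(x,0)\le M(|x|+\theta)$ in $\R^N$, where $\theta\ge0$.
\begin{enumerate}
\item[(i)] We have $v\le C_M(|x|+t+\theta)$ in $\R^N\times[0,\infty)$.
\item[(ii)] Let $0<\theta\le1/4$ and $k\le\gamma\le k+1$. If a solution $h$ satisfies $|h|\le(|x|+\theta)^\gamma$ in $B_1\times[-2\theta,0]$ and on $\partial B_1\times[0,2\theta]$, then $|h|\le C_M\theta^{\gamma-k}w_t$ in $Q_\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=(4N\delta+8)M$ and $r>\theta$. The function $2M(|x|^2+r^2)/(r-Bt)$ is a supersolution of the pressure equation for $t<r/B$, and it lies above $v$ at $t=0$. Choosing $r=\theta+|x|+2Bt$ gives (i).

By (i), the function $e^{C_Mt/\theta}(|x|^2+\theta^2)^{\gamma/2}$ is a supersolution for $L$ when $0\le t\le2\theta$. Hence $|h|\le C_M\theta^\gamma$ in $Q_{2\theta}$, and (ii) follows from Lemma \ref{carleson}.
\end{proof}

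The next lemma says that the slope of an approximate travelling wave is at most about its speed.

\begin{lemma}\label{lip}
For every $\e>0$ there is $\e'>0$ with the following property. Let $\bar v=v(\bar x,\bar t)>0$, $s>0$ and $|e|=1$. If
\[
|s\,\partial_ew-w_t|\le\e'w_t\quad\text{and}\quad v\le\e'\qquad\text{in }B_{\bar v/s}(\bar x)\times[\bar t-\bar v/s^2,\bar t],
\]
then $|\nabla v(\bar x,\bar t)|\le(1+\e)s$.
\end{lemma}

\begin{proof}
The matrix $D^2w$ has trace $u$, and its eigenvalues are at least $-C_0w_t\ge-C\e'u$. So its operator norm is at most $(1+C\e')u$. This bound is invariant under the two-parameter scaling group of the equation, which we use to reduce to $s=\bar v=1$ and to the cylinder $Q_1^-$.

The function $\hat v=k(\partial_ew)^{1/k}$ satisfies $\hat v=(1+O(\e'))v$ and $|\nabla\hat v|=(\partial_ew)^{-1/m}|\nabla\partial_ew|\le1+C\e'$. Thus $|v(x,0)-1|\le|x|+C\e'$ in $B_1$, and $v\le C$ in $Q_1^-$ by \eqref{nondeg}. By (P1), $|D^2v|\le C$ near the origin. A difference quotient with step $\sqrt{\e'}$ gives $|\nabla v(0,0)|\le1+C\sqrt{\e'}$.
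\end{proof}

\section{Solutions close to two planar fronts}\label{s3}
Let $W$ be the Baiocchi transform associated with $V$ for $t\le0$, and set $p_+=e_N/a$ and $p_-=-e_N/b$. Then $\nabla W=p_+W_t$ for $y>bt$, and $\nabla W=p_-W_t$ for $y<-at$. Throughout this section $v$ is a rescaling.

\begin{lemma}\label{ratio}
For every $\eta\in(0,1)$ there is $\e>0$ such that, if $|v-V|\le\e$ in $Q^-_{R_0}$, then
\[
|\nabla w-p_\pm w_t|\le\eta w_t\quad\text{in }Q_1^-\cap\{t\le-\eta,\ \pm y\ge-b\eta/2\}.
\]
\end{lemma}

\begin{proof}
In $Q_3^-$ we have $w=\int_{-R_0}^tu^m$ and $\Delta w=u$. So $w$, $w_t$ and $\nabla w$ tend to $W$, $W_t$ and $\nabla W$ uniformly in $Q_2^-$ as $\e\to0$. If $P$ is in the set of the statement, then $\nabla W-p_\pm W_t=0$ in $Q^-_{c\eta}(P)$. Apply Lemma \ref{carleson} in this cylinder.
\end{proof}

\begin{lemma}\label{improve}
Given $M_1$, there are $\theta\in(0,1/4]$ and $\e_1>0$ with the following property. Suppose that $v(x,0)\le M_1(|x|+1)$ in $\R^N$ and $|v-V|\le\e_1$ in $Q_1^-$. If $h$ is a solution and $|h|\le w_t$ in $Q_1$, then there are numbers $A,B$ with $|A|+|B|\le C$ such that
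\[
|h+Aw_t+B\partial_yw|\le\tfrac12w_t\quad\text{in }Q_\theta.
\]
\end{lemma}

\begin{proof}
\step{Step 1. The limit problem.} Consider the single front $a(at+y)_+$, for which Lemma \ref{carleson} also holds, and a solution with $0\le h\le W_t$ in $Q_1^-$. Let $\tau=\min\{\frac12,\frac1{4a}\}$ and $\rho=\tau/4$. Replacing $h$ by $W_t-h$ if necessary, assume that $h\ge W_t/2$ at $(e_N/2,-\tau)$.

By the interior Harnack inequality there is $K$, independent of $h$, such that $Kh\ge2W_t$ on the compact set $Q^-_{2\rho}\cap\{W_t\ge\e_0\rho^k/2\}$. Therefore $Kh-W_t\ge W_t-\e_0\rho^k$ in $Q^-_{2\rho}$, and Lemma \ref{carleson} gives $Kh\ge W_t$ in $Q^-_\rho$. So the oscillation of $h/W_t$ decreases by a fixed factor. We iterate this, and argue in the same way for the other front. We obtain $\alpha_0\in(0,1)$ such that every solution for $V$ with $|h|\le W_t$ in $Q_{1/(2C_0)}^-$ satisfies there
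\[
|h/W_t-c_\pm|\le C(|x|+|t|)^{\alpha_0}\quad\text{for }\pm y>0,
\]
with constants $|c_\pm|\le1$. If $c_++A+B/a=0$ and $c_-+A-B/b=0$, then
\begin{equation}\label{limitdecay}
|h+AW_t+B\partial_yW|\le C(|x|+|t|)^{k+\alpha_0}.
\end{equation}

\step{Step 2. Compactness.} Fix a small $\theta$, and suppose that the lemma fails for $v_j,h_j$ with $\e_1=1/j$. As in Lemma \ref{ratio}, the first derivatives of $w_j$ converge uniformly to those of $W$ in $Q^-_{1/(2C_0)}$. By interior estimates in $\{V>0\}$ and the bound $|h_j|\le\partial_tw_j$, a subsequence of $h_j$ converges uniformly there to a function $h$ as in Step 1.

For large $j$ we have $v_j(x,0)\le C_{M_1}(|x|+\theta)$ in $\R^N$. By \eqref{limitdecay}, we also have
\[
|h_j+A\partial_tw_j+B\partial_yw_j|\le C_{M_1}(|x|+\theta)^{k+\alpha_0}
\]
on the sets in Lemma \ref{forward}(ii). For $|x|\ge1/(2C_0)$ this only uses that the left side is bounded. That lemma bounds the left side by $C_{M_1}\theta^{\alpha_0}\partial_tw_j$ in $Q_\theta$. The constant does not depend on $\theta$ or on the sequence, so we reach a contradiction if $\theta$ was chosen small enough.
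\end{proof}

The last lemma is a converse to Lemma \ref{ratio}.

\begin{lemma}\label{rigid}
Given $\e,M>0$ there is $\Lambda>1$ with the following property. Suppose that $v\le M$ in $Q_2$, that $T(0,y)\le0$ for $|y|\le2$, and that $g\in\R^{N-1}$ satisfies $|g|\le1/\Lambda$. Suppose also that, in $B_2\times[-2,-1/\Lambda]$,
\[
u=0\ \text{ on }\{y=g\cdot z\},\qquad|\nabla w-p_\pm w_t|\le w_t/\Lambda\ \text{ for }\pm(y-g\cdot z)>0.
\]
Then $|v-V|\le\e$ in $Q_1^-$.
\end{lemma}

\begin{proof}
By (P1), \eqref{nondeg} and elliptic estimates, a sequence with $\Lambda\to\infty$ has a subsequence along which $u$, $w$ and $\nabla w$ converge locally uniformly in the interior of $Q_2$. It suffices to show that the limit pressure is $V$ for $t<0$.

In $\{y>0,\ t<0\}$ the limit satisfies $\nabla w=p_+w_t$. So $w=f(s)$ with $s=t+y/a$, and $f=0$ for $s<0$ because $w$ vanishes on $\{y=0\}$. From $u^m=f'$ and $u=f''/a^2$ we get $dv/ds=a^2$ wherever $v>0$. Hence $v=a^2(s-s_0)_+$ for some $s_0\ge0$.

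If $s_0>0$, then $v(\cdot,0)$ vanishes near $(0,y)$ for small $y>0$. On the other hand, $v(0,y,t)\ge t/C_0$ for $t>0$, by \eqref{nondeg} and the assumption $T(0,y)\le0$. This contradicts (P3), so $s_0=0$. The side $y<0$ is treated in the same way.
\end{proof}

\section{Persistence of the corner}\label{s4}
We first construct a barrier for quotients of solutions. We have no bound yet on the drift $2m\nabla v$ of $\LL$. The factor $(1+v/\tau)^{-k}$ below absorbs this drift, at the price of replacing the diffusion coefficient $\delta v$ by $\delta(v+\tau)$. The function $\sigma$ is a truncated form of the classical expression for the squared distance in the Heisenberg group \cite{Ga}.

\begin{lemma}\label{lyap}
Let $0<\e<1/10$, write $\tau=-t>0$, and set
\[
\sigma(z,y)=\max_{0\le\lambda\le(1-\e/2)\pi}\big(\lambda|z|+|y|\,\lambda\cot\lambda\big).
\]
There is $\e_2=\e_2(\e)>0$ such that for every $C_1$ there is $C_2=C_2(\e,C_1)$ with the following property. In any region where $v\le a|y|+\e_2|x|+C_1\tau$, there is a continuous function $\Psi$, smooth in $\{u>0\}$, such that
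\[
\LL\Psi\ge\frac{\Psi-C_2}\tau,\qquad\frac1{C_2}\exp\frac{(1-2\e)\sigma(x)}{\delta a\tau}\le\Psi\le C_2\exp\frac{\sigma(x)}{\delta a\tau}.
\]
\end{lemma}

\begin{proof}
The function $\sigma$ is $C_\e$-Lipschitz and $1$-homogeneous, and $\sigma\ge\max\{|z|,|y|\}$. At almost every point $|\nabla\sigma|=\lambda/\sin\lambda$, where $\lambda>0$ is a maximizer. The derivative in $\lambda$ is nonnegative at the maximizer, that is, $|z|\ge|y|(\lambda/\sin^2\lambda-\cot\lambda)$. It follows that $|y||\nabla\sigma|^2\le\sigma$ almost everywhere.

Let $\sigma_M$ be a mollification of $\sigma$ at a large scale $M$. By Euler's identity and Jensen's inequality, for $\xi\in\R^N$,
\begin{equation}\label{moll}
|\sigma_M-\sigma|+|\xi\cdot\nabla\sigma_M-\sigma|\le C_\e M,\qquad|\xi_N||\nabla\sigma_M|^2\le\sigma+C_\e M,\qquad|\Delta\sigma_M|\le C_\e/M.
\end{equation}
Set
\[
\beta=\frac{1-\e}{\delta a},\qquad\xi=\frac x\tau,\qquad S=\beta\sigma_M(\xi),\qquad\Psi=\Big(1+\frac v\tau\Big)^{-k}e^S.
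\]
The two-sided bound on $\Psi$ is immediate. Using $\LL v=-\mu|\nabla v|^2$, $\delta k=m$ and $m(k+1)=k\mu$, we compute
\begin{align*}
\frac{\LL\Psi}\Psi&=S_t-\delta v\Delta S-\delta v|\nabla S|^2+\frac k{v+\tau}-\frac k\tau-\frac{2m\tau}{v+\tau}\nabla v\cdot\nabla S+\frac{k\mu\tau}{(v+\tau)^2}|\nabla v|^2\\
&\ge S_t-\delta v\Delta S-\delta(v+\tau)|\nabla S|^2-\frac k\tau .
\end{align*}
In the last line we completed the square and used $m^2/(k\mu)\le\delta$. By \eqref{moll} and the bound on $v$,
\[
\tau\,\frac{\LL\Psi}\Psi\ge\e\beta\sigma(\xi)-C_\e\Big(\e_2+\frac1M\Big)|\xi|-C(\e,M,C_1).
\]
Choose $M$ large and $\e_2$ small, depending only on $\e$. Then the right side exceeds $1$ outside a bounded set of values of $\xi$, and on that set $\Psi$ is bounded.
\end{proof}

Definition \ref{def} implies that $T(0)=0$ and $T(0,y)<0$ for $0<|y|\le y_0$, if $y_0$ is small. A \emph{ridge point over $z$} is a point $X=(z,y,F(z))$ with $|y|\le y_0$ and $T(z,y)=F(z)$. Ridge points tend to the origin as $z\to0$, and $F$ is Lipschitz.

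\begin{proposition}\label{persist}
There are $M>0$ and $\alpha\in(0,1/2]$ with the following property. Let $0<\e<1/10$ and $\kappa_0>0$. If $r_0$ is small enough, then for every ridge point $X$ close enough to the origin there are $q,g\in\R^{N-1}$, with $|q|+|g|\le\kappa_0$, such that the rescaling $v=v^{X,r_0}$ satisfies
\begin{gather}
|v-V|\le\e(|x|+|t|+\varrho)\ \text{ in }Q_1^-,\qquad v\le M(|x|+|t|+\varrho)\ \text{ in }Q_1,\label{close}\\
|\nabla_zw+g\,\partial_yw+q\,w_t|\le(|x|+|t|+\varrho)^\alpha w_t\ \text{ in }Q_1.\label{tangent}
\end{gather}
Here
\[
\kappa=|q|,\qquad\varrho=\varrho(\kappa)=\exp\Big(-\exp\frac{(1-5\e)\pi}{\delta a\kappa}\Big),\qquad\varrho(0)=0.
\]
\end{proposition}

\begin{proof}
\step{Step 1. The initial scale.} Definition \ref{def} and the boundedness of $v$ give $v(x,0)\le C|x|$ in $\R^N$. By Lemma \ref{forward}(i) and (P2), $v\le C(|x|+|t|)$ for all $x$ and small $|t|$. As $r\to0$ we have $\nabla_zw^{0,r}\to0$ uniformly in $Q_1^-$. Lemma \ref{forward}(ii), with $\gamma=k+1$ and an arbitrarily small $\theta$, then shows that
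\begin{equation}\label{small}
|\nabla_zw|/w_t\to0\quad\text{as }(x,t)\to0.
\end{equation}
Consequently, given $e_0>0$, for small $r_0$ and for ridge points $X$ close to the origin the rescaling $v^{X,r_0}$ satisfies
\begin{equation}\label{initial}
|v-V|\le e_0\ \text{ in }Q^-_{R_0},\qquad|\nabla_zw|\le e_0w_t\ \text{ in }Q_1,\qquad v(x,0)\le M_0(|x|+1)\ \text{ in }\R^N,
\end{equation}
and $T(0,y)\le0$ for $|y|\le2$. The constant $M_0$ does not depend on $e_0$, which will be chosen last.

\step{Step 2. The induction.} Take $\theta$ and $\e_1$ from Lemma \ref{improve} with $M_1=\max\{a+1,2M_0\}$. Define $\alpha$ by $\theta^\alpha=1/2$, and let $r_n=\theta^n$ for $n\ge1$. Within this induction we work in the rescaled variables, and $r_n$ stands for $1$ when $n=0$. Take $\e_2\le\min\{\e,\e_1/3\}$ as in Lemma \ref{lyap}. Consider the statements
\begin{align*}
(A_n)&\qquad|v-V|\le\e_2(|x|+|t|+r_n)\quad\text{in }Q_1^-,\\
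(B_n)&\qquad|\partial_iw+g^n_i\partial_yw+q^n_iw_t|\le2^{-n}e_0w_t\quad\text{in }Q_{r_n},\quad i=1,\dots,N-1.
\end{align*}
They hold for $n=0$, with $q^0=g^0=0$. Suppose that they hold up to $n$. Then $v(x,0)\le M_1(|x|+r_n)$ in $\R^N$, so $v\le M(|x|+|t|+r_n)$ in $Q_1$ by Lemma \ref{forward}(i). Lemma \ref{improve} at scale $r_n$ gives $(B_{n+1})$, with
\[
|q^{n+1}-q^n|+|g^{n+1}-g^n|\le C2^{-n}e_0.
\]
Summing these increments shows that $|q^n|+|g^n|\le Ce_0$. It also shows that, for small $e_0$, \eqref{tangent} holds with $q^n,g^n,r_n$ in place of $q,g,\varrho$.

We prove below that $(A_{n+1})$ holds whenever $r_n>\varrho(|q^n|)$. The proposition follows by stopping at the first $n$ with $r_n\le\varrho(|q^n|)$. If there is no such $n$, then $q^n\to0$ and we pass to the limit.

So write $q=q^n$, $g=g^n$, $\kappa=|q|$, and assume that $r_n>\varrho(\kappa)$. Let $\Lambda$ be given by Lemma \ref{rigid} for $\e_2$ and $M(4+1/\theta)$, and let $\tau_1=r_{n+1}/\Lambda$. For $\tau=-t\ge\tau_1$, statement $(A_n)$ gives the hypothesis of Lemma \ref{lyap} with $C_1=1+\Lambda/\theta$. Let $\Psi$ and $C_2$ be as in that lemma. In the remaining steps we choose first $\tau_0$ and then $e_0$ small, depending on these constants but not on $n$.

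\step{Step 3. A dry hyperplane.} Let
\[
D(\tau)=\min\Big\{\frac{(1-2\e)\pi}\kappa,\ \tau^{-\alpha/2}\Big\},\qquad\mathcal G=\{\tau_1\le\tau\le\tau_0,\ \sigma(x)\le\tau D(\tau)\}\subset Q_1^-.
\]
Since $g$ is small, $\sigma(z,g\cdot z)\ge(1-\e)\pi|z|$. On $\mathcal G\cap\{y=g\cdot z\}$ we therefore have $\kappa|z|\le(1-\e)\tau$ and $|z|\le\tau^{1-\alpha/2}$. Integrating \eqref{tangent}, with $r_n$ in place of $\varrho$, by means of \eqref{level}, we find
\[
T(z,g\cdot z)\ge-\kappa|z|-C(|z|+r_n)^\alpha|z|\ge-(1-\e)\tau-CC_1\tau^{(1+\alpha)(1-\alpha/2)}>-\tau.
\]
The last inequality holds for small $\tau_0$, because the exponent is larger than $1$. Thus $u=0$ on $\mathcal G\cap\{y=g\cdot z\}$.

\step{Step 4. Comparison on each side.} Let $\eta=\exp\big(-\frac{(1-4\e)\pi}{\delta a\kappa}\big)$, with $\eta=0$ if $\kappa=0$, and
\[
\Theta=C_2(\eta+\tau)\Psi+C_2^2\Big(\eta\log\frac1\tau+\tau_0-\tau\Big).
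\]
Lemma \ref{lyap} gives $\LL\Theta\ge0$. On the lateral boundary of $\mathcal G$ it gives $C_2\Psi\ge\min\{1/\eta,1/\tau\}$, so $\Theta\ge1$ there. We claim that
\begin{equation}\label{sides}
|\nabla w-p_\pm w_t|\le\big(\tau_0+(C_0+1/b)\Theta\big)w_t\quad\text{in }\mathcal G\cap\{\pm(y-g\cdot z)>0\}.
\end{equation}
By \eqref{ids}, the right side is a supersolution and each component of $\nabla w-p_\pm w_t$ is a solution. The inequality holds on the lateral boundary by \eqref{semi}, and on the hyperplane by Step 3. It holds at $\tau=\tau_0$ by Lemma \ref{ratio} and \eqref{initial}, if $e_0$ is small. The maximum principle proves the claim.

\step{Step 5. Proof of $(A_{n+1})$.} Points with $|x|\le2\Lambda\tau$ and $\tau_1\le\tau\le\tau_0$ belong to $\mathcal G$. At such points $\Psi\le C_\e$, and the assumption $r_n>\varrho(\kappa)$ gives
\[
\Theta\le C_\e\Big(\tau_0+\eta+\eta\log\frac1{r_n}\Big)\le C_\e\Big(\tau_0+\exp\Big(-\frac{\e\pi}{\delta a\kappa}\Big)\Big).
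\]
For small $\tau_0$ and $e_0$, the right side of \eqref{sides} is therefore at most $w_t/\Lambda$ at these points. Lemma \ref{rigid} now applies at every scale $\rho\in[r_{n+1},\tau_0/2]$, and gives $|v-V|\le\e_2\rho$ in $Q^-_\rho$. For $\rho\in[\tau_0/2,1]$ the same bound follows from \eqref{initial}. This implies $(A_{n+1})$.
\end{proof}

From now on $\e$ is small and $\kappa_0\le\e$ is small depending on $\e$. In particular $\varrho^\alpha\le\kappa^2$.

\begin{lemma}\label{slope}
In the setting of Proposition \ref{persist},
\begin{gather}
|T(z,y+g\cdot z)-T(0,y)-q\cdot z|\le C(|z|+|y|+\varrho)^\alpha|z|\quad\text{for }|z|+|y|\le c,\label{Tsplit}\\
T(0,y)\ge-(1+C\e)y/a\quad\text{for }\varrho\le y\le c.\label{Tlower}
\end{gather}
If the collision is simultaneous, then $\kappa=0$ for all ridge points near the origin. If it is not, then for every neighborhood of the origin and every small enough $\kappa_*>0$, there is a ridge point in that neighborhood with $|\kappa-\kappa_*|\le C\kappa_*^2$.
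\end{lemma}

\begin{proof}
Estimate \eqref{Tsplit} follows from \eqref{tangent} and \eqref{level}. By \eqref{close}, $v(0,y,-y/a)\le C\e y$ for $\varrho\le y\le c$, and then \eqref{nondeg} gives \eqref{Tlower}.

Estimate \eqref{close} also gives $T(0,y)\le-|y|/(2a)$ for $\varrho\le|y|\le c$. As $T$ is Lipschitz, the maximizers of $T(z,\cdot)$ satisfy $|y|\le C|z|+\varrho$ for small $z$. Return to the original variables, and let $X$ lie over $\bar z$. Then \eqref{Tsplit} yields, for small $\zeta$,
\begin{equation}\label{Fexp}
|F(\bar z+\zeta)-F(\bar z)-q\cdot\zeta|\le C\big((|\zeta|/r_0)^\alpha+\kappa^2\big)|\zeta|.
\end{equation}
If $F$ is differentiable at $\bar z$ with zero gradient, this forces $\kappa\le C\kappa^2$, and so $\kappa=0$. This settles the simultaneous case. By \eqref{small}, it also shows that $\kappa=0$ over $\bar z=0$ in all cases.

Suppose now that $F$ is not constant in any ball around $0$, and fix a small such ball. Let $d=r_0\kappa_*^{2/\alpha}$, and consider the continuous function
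\[
J(\bar z)=d^{-1}\max_{|\zeta|=d}|F(\bar z+\zeta)-F(\bar z)|.
\]
By \eqref{Fexp}, $|J(\bar z)-\kappa|\le C(\kappa_*^2+\kappa^2)$. In particular $J(0)<\kappa_*$. Take a segment in the ball with different values of $F$ at its endpoints, and divide it into steps of length $d$. This shows that $\sup J$ is bounded below by a positive number independent of $\kappa_*$. So $J(\bar z)=\kappa_*$ for some $\bar z$ in the ball, and there $|\kappa-\kappa_*|\le C\kappa_*^2$.
\end{proof}

\section{Gradient estimates}\label{s5}
\begin{proposition}\label{upper}
For every small $\e>0$ there is a neighborhood of the origin in which
\[
|\nabla v|\le(1+C\e)\frac{\delta a}\pi\log\log\frac1v\quad\text{wherever }v>0.
\]
If the collision is simultaneous, then $|\nabla v|\le C$ near the origin.
\end{proposition}

\begin{proof}
Let $P$ be close to the origin, with $v(P)>0$, and let $X$ be a ridge point with the same $z$-coordinate. In the variables of Proposition \ref{persist} we have $P=(0,y,t)$, where $\rho=|y|+|t|>0$ is small. Rescaling does not change $\nabla v$.

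\step{Case 1: $\rho\ge\varrho$.} We show that $|\nabla v(P)|\le C$. Rescale once more by $2\rho$. Then $|y|+|t|=1/2$, $v\le C$ in $Q_2$, and $|v-V|\le C\e$ in $Q^-_{R_0}$.

Let $\e'$ be the constant of Lemma \ref{lip} for the tolerance $1$, and let $\eta=\min\{\frac14,\frac1{8a},\frac{\e'}a\}$. If $t\ge-\eta$, then $t\ge1/4$ or $|y|\ge1/4$. In the first case $v(P)\ge c$ by \eqref{nondeg} and $T(0,y)\le0$. In the second case $v(P)\ge v(0,y,-\eta)/C_0\ge c$.

Let $c_1<c$ be a small constant. If $v(P)\ge c_1$, the gradient bound follows from (P1). Otherwise $t<-\eta$, and we may assume that $y\ge0$, the other side being analogous. For small $\e$, Lemma \ref{ratio} gives $|a\,\partial_yw-w_t|\le\e'w_t$ in the cylinder of Lemma \ref{lip} with $s=a$. By H\"older continuity $v\le\e'$ there, if $c_1$ is small. So $|\nabla v(P)|\le2a$.

\step{Case 2: $\rho<\varrho$.} Now $\kappa>0$, so by Lemma \ref{slope} this case does not occur for simultaneous collisions. Define $s>0$ and a unit vector $e$ by $se=-(q,g\cdot q)/\kappa^2$. Then $1/\kappa\le s\le(1+\e)/\kappa$. By \eqref{close} and \eqref{tangent},
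\[
v\le C\varrho,\qquad|s\,\partial_ew-w_t|\le C\kappa^{-1}\varrho^\alpha w_t\le C\kappa w_t\qquad\text{in }Q_{2\varrho}.
\]
For small $\kappa_0$ the cylinder of Lemma \ref{lip} at $P$ lies in $Q_{2\varrho}$, and that lemma gives
\[
|\nabla v(P)|\le\frac{(1+\e)^2}\kappa=\frac{(1+\e)^2}{1-5\e}\,\frac{\delta a}\pi\log\log\frac1\varrho.
\]
In the original variables $v(P)\le Cr_0\varrho\le\varrho$, which completes the proof.
\end{proof}

\section{A lower bound for supersolutions}\label{s6}
In the next lemma, the pressure is assumed to resemble the front $(t+x\cdot\nu)_+$ only where a given supersolution is small. We show that if this front is overtaken at distance $D$, then the supersolution cannot be much smaller than $e^{-\pi D/\delta}$. The barrier is a bump which travels along one arch of a cycloid.

\begin{lemma}\label{cycloid}
For every $\e\in(0,1/10)$ there is $C_\e$ with the following property. Let $0<\vartheta<1/C_\e$, let $\nu$ be a unit vector, and let $\zeta\perp\nu$ satisfy $D:=|\zeta|\le1/\vartheta$. Let $v$ be the pressure of a solution in $B_{4D+8m}\times[-1,0]$, and let $f\ge0$ be smooth with $\LL f\ge0$ in $\{v>0\}$. Assume that
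\begin{enumerate}
\item[(a)] $|\nabla v-\nu|\le\vartheta^6$ wherever $0<v<\vartheta^{-2}$ and $f<1$;
\item[(b)] $0<v(0,0)\le\vartheta^2$;
\item[(c)] $v(\cdot,-1)\ge2\vartheta$ in $B_{4\vartheta}(\zeta+\nu)$.
\end{enumerate}
Then $f(0,0)\ge\vartheta^{C_\e}\exp\big(-(1+C\e)\pi D/\delta\big)$.
\end{lemma}

\begin{proof}
\step{Step 1. The barrier.} For $t\in[-1,-\e]$ let $\phi=2\pi(t+1)/(1-\e)$ and
\[
\gamma_0(t)=\Big(1-\frac{\phi-\sin\phi}{2\pi}\Big)\zeta+D\,\frac{1-\cos\phi}{2\pi}\,\nu,
\]
and let $\gamma_0=0$ on $[-\e,0]$. Then
\begin{equation}\label{action}
|\gamma_0'|^2=\frac{4\pi D}{(1-\e)^2}\,\gamma_0\cdot\nu.
\end{equation}
Set
\[
\ell(t)=\min\{\vartheta+\mu(t+1),-\mu t\},\qquad\gamma=\gamma_0+\ell\nu,\qquad Y=\gamma\cdot\nu\ge\ell.
\]
Define the width of the bump by $d(t)=\e Y(t)$ on $[-1,-\e]$ and $d(t)=\e\mu(\e-t)/2$ on $[-\e,0]$. These functions are continuous and piecewise smooth. We use $v$ itself as the coordinate in the direction $\nu$, by setting
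\[
\Phi=x-(x\cdot\nu)\nu+v\nu,\qquad\xi=\frac{\Phi-\gamma(t)}{d(t)},\qquad Z=v-x\cdot\nu-t.
\]
Let $K(\xi)=-n\log(1-|\xi|^2)$ for $|\xi|<1$. Given any fixed $C$, we can choose $n=n(\e)$ so large that $C|D^2K|\le\e|DK|^2+C_\e$. For a nondecreasing function $A$ with $A(-1)=0$, to be chosen below, define
\[
G=A(t)+\vartheta^{-4}Z^2+K(\xi),\qquad\psi=e^{-G}-e^{-1/\vartheta^2},\qquad U=\{v>0,\ |\xi|<1,\ \psi>f\}.
\]
We shall prove that $U$ is empty.

In $U$ we have $f<1$, $|Z|<\vartheta$ and $v\le2(D+\mu)<\vartheta^{-2}$, so (a) applies. Moreover $|x|\le4(D+\mu)+2$, so $U$ stays away from the lateral boundary. A point of $\overline U$ with $t=-1$ would satisfy $v\le(1+\e)\vartheta$ and $|x-\zeta-\nu|\le4\vartheta$, which (c) excludes.

\step{Step 2. The differential inequality.} By (a) and \eqref{ids}, in $U$ we have
\[
D_x\Phi=I+O(\vartheta^6),\qquad\LL\Phi=-\mu\nu+O(\vartheta^6),\qquad|\nabla Z|\le\vartheta^6,
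\]
and $\LL Z=-\mu|\nabla v|^2+2m\nabla v\cdot\nu-1=O(\vartheta^6)$. Writing $\Pi=DK(\xi)/d$, we obtain for small $\vartheta$
\[
-e^G\LL\psi=\LL G+\delta v|\nabla G|^2\ge A'-E,
\]
where
\[
E=\Pi\cdot(\gamma'+\mu\nu+d'\xi)+C\vartheta^6|\Pi|-(1-2\e)\delta v|\Pi|^2+C_\e\frac v{d^2}+2.
\]

For $t<-\e$ we have $|v-Y|\le\e Y$ and $|\gamma'+\mu\nu+d'\xi|\le(1+\e)|\gamma_0'|+C$. Maximizing in $\Pi$ and using \eqref{action},
\[
E\le\frac{\big((1+\e)|\gamma_0'|+C\big)^2}{4(1-2\e)(1-\e)\delta Y}+\frac{C_\e}Y+2\le(1+C\e)\frac{\pi D}\delta+\frac{C_\e}\ell.
\]
For $t>-\e$ we have $\gamma'+\mu\nu=0$, $d'=-\e\mu/2$, $d\ge\e^2\mu/2$ and $v\le C$. Since $\Pi$ is a nonnegative multiple of $\xi$, the first two terms of $E$ have a nonpositive sum when $|\xi|\ge1/2$. They are bounded by $C_\e$ when $|\xi|\le1/2$. So $E\le C_\e$ for these times.

Take $A'$ equal to these upper bounds for $E$. Then $\LL\psi\le0$ in $U$, except at finitely many times, and
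\[
A(0)\le(1+C\e)\frac{\pi D}\delta+C_\e\log\frac1\vartheta.
\]

\step{Step 3. Conclusion.} The function $u^m(\psi-f)$ is positive in $U$, is a subsolution for $L$ there, and tends to $0$ on the parabolic boundary of $U$. So $U$ is empty, by the maximum principle. At $(0,0)$, assumption (b) gives $|\xi|\le1/2$ and $|Z|\le\vartheta^2$. Hence $G\le A(0)+C_\e\le\vartheta^{-2}-1$ there, and $f(0,0)\ge\psi(0,0)\ge\frac12e^{-A(0)-C_\e}$.
\end{proof}

\section{Optimality of the gradient estimates}\label{s7}
We now show that the corner is rounded below the scale predicted in the introduction.

\begin{proposition}\label{round}
There is $C_3$ with the following property. In the setting of Proposition \ref{persist}, let $\kappa>0$ be small enough, depending on $\e$, and let $R\in(0,1)$ satisfy
\[
\log\log\frac1R\ge(1+2C_3\sqrt\e)\frac\pi{\delta a\kappa}.
\]
Then $T(0,R)\ge-2\sqrt\e\,\kappa R$.
\end{proposition}

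\begin{proof}
Write $\bar T(y)=T(0,y)\le0$, and suppose that $\bar T(R)<-2\sqrt\e\,\kappa R$. Let $R_1=\exp(-1/\kappa^2)$, so that $\varrho\le R_1$ and $R\le\kappa R_1$. All the points considered below lie in $Q_{\sqrt{R_1}}$. There the errors in \eqref{tangent} and \eqref{Tsplit} are at most $e_1w_t$ and $e_1|z|$, where $e_1=CR_1^{\alpha/2}$. For any fixed $C$, we have $e_1\ll e^{-C/\kappa}$ as $\kappa\to0$.

For $R\le\rho\le\kappa R_1$ let
\[
\mathcal R_\rho=\{(z,y+g\cdot z):|z|\le\rho,\ \rho\le y\le2\rho\}.
\]
We take $\lambda$ small depending on $\kappa$ and $\rho$. Fix $\bar x\in\mathcal R_\rho$, and set $\bar t=T_\lambda(\bar x)=O(\rho)$ and $p=(p',p_N)=\nabla T_\lambda(\bar x)$.

\step{Step 1. The slope.} By semiconcavity, $\bar T(y)/y\le-2\sqrt\e\,\kappa+CR_1$ for $R\le y\le R_1$. Using semiconcavity again, compare $p_N$ with the difference quotients of $y\mapsto T_\lambda(z,y+g\cdot z)$ on $[0,y]$ and on $[y,R_1]$. With \eqref{Tsplit} and \eqref{Tlower}, this gives
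\[
\sqrt\e\,\kappa\le-p_N\le(1+C\e)/a.
\]
Also $|p'+gp_N-q|\le e_1$, by \eqref{tangent}. Hence $\kappa/2\le|p|\le(1+C\e)/a$.

\step{Step 2. A supersolution which detects planar fronts.} Let
\[
\mathcal M=D^2_{x,t}w+C_0w_tI,\qquad H=\sum_{i=1}^N\mathcal M\xi_i\cdot\xi_i,
\]
where $\xi_i\in\R^{N+1}$ has the $i$-th coordinate vector as its space component and $p_i$ as its time component. By \eqref{semi} and \eqref{ids}, $H\ge0$ and $LH\ge0$. By \eqref{level},
\begin{equation}\label{Htarget}
H/w_t\le-\Delta T_\lambda(\bar x)+C\quad\text{at }(\bar x,\bar t).
\end{equation}
We claim that, for small $\eta$, at any point of $\{u>0\}$,
\begin{equation}\label{detect}
H\le\eta^2u\ \text{ and }\ v\le\eta^2\quad\Longrightarrow\quad\Big|\nabla v+\frac p{|p|^2}\Big|\le\frac{C\eta}{|p|}.
\end{equation}
Indeed, $\mathcal M\ge0$ is the Gram matrix of some vectors $A_1,\dots,A_N,A_t$. We have
\[
\sum_i|A_i|^2=u+NC_0w_t=(1+O(\eta^2))u,\qquad\sum_i|A_i+p_iA_t|^2=H\le\eta^2u.
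\]
So $|p||A_t|=(1+O(\eta))\sqrt u$. The claim follows from $u\,\partial_iv=A_i\cdot A_t=-p_i|A_t|^2+O(\eta\sqrt u\,|A_t|)$.

\step{Step 3. Strict concavity of the arrival time.} Let $s=1/|p|\le2/\kappa$, $\nu=-sp$, $\tau=\rho/\kappa$ and $\vartheta=\kappa^3$. We apply Lemma \ref{cycloid} to
\[
\tilde v(x,t)=\frac{v(\bar x+s\tau x,\bar t+\tau t)}{s^2\tau},\qquad f(x,t)=\kappa^{-50}\rho\,\frac H{w_t}(\bar x+s\tau x,\bar t+\tau t).
\]
Where $\tilde v<\vartheta^{-2}$ we have $v\le4\rho\kappa^{-9}\le\kappa^{40}$. If also $f<1$, then $H\le\kappa^{50}uv/\rho\le\kappa^{40}u$. So \eqref{detect} with $\eta=\kappa^{20}$ gives (a). Condition (b) holds for small $\lambda$.

To check (c), we follow the tangent plane of $T_\lambda$ to a place where the gap has already closed. Let $z^*=-(1+\e)\tau q/\kappa^2$ and $x^*=(z^*,y^*+g\cdot z^*)$, where $y^*$ is determined by $p\cdot(x^*-\bar x)=-\tau$. Since
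\[
p\cdot x^*=-(1+\e)\tau+p_Ny^*+O(e_1\tau/\kappa),\qquad p\cdot\bar x=O(\kappa\tau),
\]
we have $p_Ny^*=\e\tau+O(\kappa\tau)$. By Step 1, $|y^*|\le2\sqrt\e\,\tau/\kappa$, and so $|x^*-\bar x|\le(1+C\sqrt\e)\tau/\kappa$. Therefore $x^*-\bar x=s\tau(\zeta+\nu)$, where $\zeta\perp\nu$ and
\[
D=|\zeta|\le\frac{1+C\sqrt\e}{s\kappa}\le\frac{1+C\sqrt\e}{a\kappa}.
\]
The cylinder of Lemma \ref{cycloid} corresponds to one of radius at most $C\tau/\kappa\ll\sqrt{R_1}$.

By \eqref{Tsplit} and $\bar T\le0$, we have $T(x^*)\le-(1+\e)\tau+O(\kappa\tau)$. Then \eqref{nondeg} gives $v(\cdot,\bar t-\tau)\ge c\e\tau$ in $B_{c\e\tau}(x^*)$. That is, $\tilde v(\cdot,-1)\ge c\e\kappa^2$ in $B_{c\e\kappa}(\zeta+\nu)$, and (c) follows.

For small $\kappa$, powers of $\kappa$ can be absorbed in the exponential. So Lemma \ref{cycloid} and \eqref{Htarget} give, for a suitable $C_3$,
\begin{equation}\label{concave}
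-\Delta T_\lambda\ge\frac{\eta_*}\rho\quad\text{in }\mathcal R_\rho,\qquad\eta_*=\exp\Big(-(1+C_3\sqrt\e)\frac\pi{\delta a\kappa}\Big).
\end{equation}

\step{Step 4. Summation over scales.} Letting $\lambda\to0$, we obtain \eqref{concave} for $T$ in the sense of distributions. In the coordinates $(z,y)$ which parametrize $\mathcal R_\rho$, the Laplacian is
\[
(1+|g|^2)\partial_{yy}+\Delta_z-2g\cdot\nabla_z\partial_y,
\]
and $T=\bar T(y)+q\cdot z+O(e_1\rho)$. Test the inequality with $\rho^{1-N}\varphi(z/\rho)\chi(y/\rho)$. Here $\varphi\ge0$ is a fixed test function in the unit ball with integral $1$, and $\chi\in C_c^\infty(1,2)$ satisfies $0\le\chi\le1$ and $\int\chi\ge1/2$. We get
\[
(1+|g|^2)\big\langle-\bar T'',\chi(\cdot/\rho)\big\rangle\ge\eta_*/2-Ce_1\ge\eta_*/4.
\]
So the nonnegative measure $C-\bar T''$ has mass at least $\eta_*/8$ on each interval $(\rho,2\rho)$ with $R\le\rho\le\kappa R_1$. Its total mass on $(0,R_1)$ is at most $C$, because $\bar T$ is Lipschitz. Hence $\log(\kappa R_1/R)\le C/\eta_*$. For small $\kappa$ this contradicts the assumption on $R$.
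\end{proof}

\begin{proposition}\label{lower}
If the collision is not simultaneous, then for every small $\rho>0$
\[
\liminf_{r\to0}\frac{\omega_\rho(r)}{r\log\log(1/r)}\ge\frac{\delta a}\pi.
\]
\end{proposition}

\begin{proof}
Fix a small $\e$ and the corresponding $r_0$. Given a small $r$, let $R=\sqrt r$ and define $\kappa_*$ by
\[
\log\log\frac1R=(1+3C_3\sqrt\e)\frac\pi{\delta a\kappa_*}.
\]
By Lemma \ref{slope} there is a ridge point $X\in Q_{\rho/2}$ with $|\kappa-\kappa_*|\le C\kappa_*^2$. We work with $v^{X,r_0}$.

By Proposition \ref{round}, semiconcavity and \eqref{Tsplit}, we have $|T-q\cdot z|\le3\sqrt\e\,\kappa R$ in $B_{R/4}(Re_N/2)$. Rotate the $z$-variables so that $q\cdot z=\kappa x_1$, and let
\[
\tilde v(x,t)=\frac{4\kappa}R\,v\Big(\frac R2e_N+\frac R4x,\ \frac{\kappa R}4t\Big).
\]
This is again a pressure, and its arrival time satisfies $|\tilde T-x_1|\le12\sqrt\e$ in $B_1$.

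Define $\Gamma$ by $\omega_\rho(r_0r)=\Gamma r_0r/\kappa$. We claim that $\Gamma\ge1-C\e^{1/4}$, and we may suppose that $\Gamma<1$. Starting from any point, move in the $x_1$-direction in steps of length $4r/R\le\sqrt\e$ until the zero set is reached. This gives
\[
\tilde v\le\Gamma(t-x_1+13\sqrt\e)_+\quad\text{in }B_{1/2}\times[-1/4,0].
\]
Let $\tau=c(1-\Gamma)$ and
\[
\psi=t-x_1+13\sqrt\e-\frac{1-\Gamma}2(t+\tau)+2\tau|x|^2.
\]
For small $c$ we have $\psi_t=\frac{1+\Gamma}2\ge\Gamma(|\nabla\psi|^2+\delta\psi\Delta\psi)$ in $B_{1/2}\times[-\tau,0]$. So $\Gamma\psi_+$ is a supersolution of the pressure equation in this cylinder. It lies above $\tilde v$ on the parabolic boundary, and hence inside.

At $t=0$ and $x=(-13\sqrt\e,0,\dots,0)$ we have $\tilde v>0$, and therefore $\psi>0$. This means that $(1-\Gamma)^2\le C\sqrt\e$, which proves the claim.

Since $\log\log(1/R)\sim\log\log(1/(r_0r))$ as $r\to0$, the lower limit in the statement is at least $(1-C\e^{1/4})\delta a/\pi$. Now let $\e\to0$.
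\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) is contained in Proposition \ref{upper}. For part (ii), let $\Gamma_0$ be the upper limit in \eqref{gradlaw}. Proposition \ref{upper} gives $\Gamma_0\le\delta a/\pi$.

Let $\Gamma>\Gamma_0$ and let $\rho$ be small. Then the spatial gradient of $\max\{v,r\}$ in $Q_\rho$ is at most $\Gamma\log\log(1/r)$, and so
\[
\omega_\rho(r)\le r+\Gamma r\log\log(1/r).
\]
Together with Proposition \ref{lower}, this proves both $\Gamma_0=\delta a/\pi$ and \eqref{modlaw}.
\end{proof}

\subsection{Merging droplets}
We use the following result of Kienzler, Koch and V\'azquez \cite[Theorem 2]{KKV}. For nonnegative, bounded, compactly supported data of positive mass, and for all large $t$, the free boundary is a smooth hypersurface. The pressure is smooth up to it, with nonzero gradient there. Moreover, the support lies between two balls around the center of mass, whose radii tend to infinity and differ by $o(1)$.

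\begin{proof}[Proof of Corollary \ref{cor}]
Let $U_1$ and $U_2$ be the solutions with data $u_1$ and $u_2(\cdot-\xi)$, and let $t_0$ be the first time at which their supports meet. Then $u=U_1+U_2$ for $t\le t_0$, and $t_0\to\infty$ as $|\xi|\to\infty$. For large $|\xi|$, the sets $\Omega_i=\{U_i(\cdot,t_0)>0\}$ are therefore smooth and disjoint.

The compact set $\Sigma=\partial\Omega_1\cap\partial\Omega_2$ is nonempty. It lies in the intersection $\mathcal E$ of the two outer balls. The inner balls do not overlap, so the convex set $\mathcal E$ is far from both centers and does not meet $\operatorname{supp}u_0$. At each point of $\Sigma$ the two fronts are tangent. Taylor's formula and the identity $v_t=|\nabla v|^2$ on the fronts show that it is a collision point at time $t_0$.

Suppose that all these collisions are simultaneous. Near a point of $\Sigma$ the two fronts are graphs over the common tangent plane, and by (P3) we have $F>t_0$ wherever the graphs differ. So they coincide locally, and $\Sigma$ is open in $\partial\Omega_1$. Hence $\Sigma$ contains a closed hypersurface $S$, with $\Omega_1$ on one side and $\Omega_2$ on the other.

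The bounded region enclosed by $S$ lies in $\mathcal E$, so $u_0=0$ there. By (P2), $u=0$ on $S$ for all $t\le t_0$. The comparison principle gives $u(\cdot,t_0)=0$ in the enclosed region. This is a contradiction, because the region meets $\Omega_1$ or $\Omega_2$.
\end{proof}

\end{document}
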